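# Inference in Sparse Panels with Nonparametric Two-Way Heterogeneity

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine how many observations per fixed effect are needed for root-$n$ inference on the slope of a linear regression that contains an unknown function of two sets of latent effects. The data are $n$ entries of an $N\times T$ array, and the chance of seeing an entry may depend on the effects, as in matched employer–employee data. Let the effects be strongly identified and of dimension $d$, let the unknown functions have smoothness $s>1$, and let each row and column be observed about $D=n^{\kappa}$ times. If $s>\max\{d,1/\kappa\}/2$, we give a polynomial-time estimator with the same normal limit as the oracle that knows the heterogeneity. If $s<\max\{d,1/\kappa\}/2$, no estimator is uniformly root-$n$ consistent. For $s>d/2$, the minimax rate is $n^{-1/2}+D^{-s}$ up to logarithms. We assume no additivity, likelihood or finite rank.

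## 1 Introduction

Consider the regression

$$
Y_{it}=X_{it}'\beta+g(\alpha_i,\gamma_t)+\varepsilon_{it},\qquad i\le N,\quad t\le T, \tag{1}
$$

in which $(Y_{it},X_{it})$ is recorded only when an indicator $A_{it}$ equals one. The effects $\alpha_i$ and $\gamma_t$ are latent and the function $g$ is unknown. Both the $K$ regressors and the indicator may depend on the effects. We write $p$ for the probability that an entry is recorded, and set

$$
n=pNT,\qquad D=p\min\{N,T\}.
$$

Thus $n$ is the expected sample size, and $D$ is the number of observations per fixed effect on the side of the array that has fewer.

A balanced panel has $p=1$. Data on workers and firms, students and teachers, or banks and borrowers have $p$ close to zero and $D$ far below $\sqrt n$. The standard theory for such data takes $g$ to be additive (Abowd et al., 1999; Jochmans and Weidner, 2019; Kline et al., 2020) or the types to be discrete (Bonhomme et al., 2019). The theory for $\beta$ with nonparametric $g$ has been developed for balanced panels.

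Our main result locates the boundary of root-$n$ inference in (1). Suppose that $N\asymp T$, that both effects have dimension $d$, and that the unknown functions have Hölder smoothness $s>1$. Then oracle inference is possible above

$$
s^{*}=\frac12\max\Big\{d,\ \frac{\log n}{\log D}\Big\}, \tag{2}
$$

and uniform root-$n$ consistency is impossible below it. In particular, any positive power of $n$ observations per effect suffices when the functions are smooth enough. The positive result also covers unequal $N$ and $T$ and unequal dimensions.

The obstacle is that $D$ observations locate an effect only to within $D^{-1/2}$. Heuristically, an orthogonal score evaluated at estimated effects has bias of order $D^{-1}$, and two-way differencing lowers this to $D^{-2}$. The latter is negligible only if $D\gg n^{1/4}$. We lower the bias to $D^{-s}$, up to logarithms, and show that it cannot be lowered further.

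The estimator has three ingredients. First, we estimate the conditional means of outcome and regressors twice, independently. Only the conditional biases of these estimates must be smaller than $n^{-1/4}$; their errors may be far larger. Second, we construct several independent proxies for every effect and regress locally on products of distinct proxies. The conditional means of such products approximate smooth functions as well as polynomials in the true effects do. Third, we remove the errors-in-variables bias of this regression by repeatedly fitting its residuals on fresh rows and columns.

The closest earlier work is Freeman and Kristensen (2026a), who combine an orthogonal score, eigenfunction proxies and a two-way smoother. Their primitive conditions for $\sqrt{NT}$ inference concern a balanced panel with $N\asymp T$, heterogeneity that is additive across the coordinates of the effects, and Sobolev smoothness above $8d/3$. For a balanced panel with $N\asymp T$, condition (2) asks for Hölder smoothness $s>\max\{1,d/2\}$ and no additivity. They allow weakly dependent errors, which we do not. Freeman and Weidner (2023) obtain convergence rates, and Chen and Freeman (2026) develop inference that retains exogenous factor variation in the regressors. Beyhum and Mugnier (2025) prove asymptotic normality when row and column averages identify the effects and, up to logarithms, $\max\{N,T\}=o(\min\{N,T\}^3)$. That is the condition $D\gg n^{1/4}$. The theory in all four papers is for $p=1$. Bonhomme, Jochmans and Weidner (2026) remove incidental parameter bias to any order, also in networks, but require a parametric likelihood.

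Several of our tools have precedents. The score is Robinson's (1988), and the use of two independent undersmoothed first steps is due to Newey and Robins (2018); see also McClean et al. (2024). Spectral proxies and block splitting follow Freeman and Weidner (2023) and Freeman and Kristensen (2026a,b). Local principal components appear in Cheng and Wu (2013) and Feng (2020). Hausman et al. (1991) use repeated measurements in polynomial regression, and Agarwal et al. (2017) invert a matrix by an iteration with independent samples. Here the measurements must themselves be built from a sparse array, and each measures a slightly different unknown function of the effect.

Section 2 sets out the model and an expansion for general first-step estimators. Section 3 constructs our first step, and Section 4 gives its asymptotic theory. Section 5 contains the lower bounds and Section 6 concludes. Proofs are in the Appendix.

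## 2 A general expansion for estimators of $\beta$

### 2.1 Assumptions

Let $Z_{it}=(Y_{it},X_{it}')'$, and let $\mathbb E_{it}$ denote expectation given $(\alpha_i,\gamma_t)$ and $A_{it}=1$. Define

$$
\Gamma_{Z,it}=g_Z(\alpha_i,\gamma_t)=\mathbb E_{it}[Z_{it}],\qquad g_Z=(g_Y,g_X')',\qquad \eta_{it}=X_{it}-g_X(\alpha_i,\gamma_t).
$$

Limits are taken as $N,T,n\to\infty$, and the distribution of the data may change along the sequence. The dimensions $K,d_\alpha,d_\gamma$, the smoothness $s>1$ and a large constant $M$ are fixed.

**Assumption 1 (Sampling).** Each of the supports $\Omega_\alpha,\Omega_\gamma$ is a unit cube or a torus $(\mathbb R/2\pi\mathbb Z)^d$, of dimension $d_\alpha$ and $d_\gamma$ respectively. The sequences $(\alpha_i)$ and $(\gamma_t)$ are i.i.d. and independent of each other, with densities in $[1/M,M]$. Given all effects, the pairs $(A_{it},A_{it}Z_{it})$ are independent, with laws that depend only on $(\alpha_i,\gamma_t)$. Moreover,

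$$
\Pr(A_{it}=1\mid\alpha_i,\gamma_t)=p\,\pi(\alpha_i,\gamma_t),\qquad 1/M\le\pi\le M,\qquad \mathbb E\pi=1 .
$$

The unknown function $\pi$ describes sorting on the latent effects.

**Assumption 2 (Errors).** We have $\|\beta\|\le M$, $\mathbb E_{it}[\varepsilon_{it}]=0$, $\mathbb E_{it}[\eta_{it}\varepsilon_{it}]=0$ and $\mathbb E_{it}[\exp(\|Z_{it}\|/M)]\le2$. The eigenvalues of $\Omega_X=\mathbb E[\eta_{it}\eta_{it}'\mid A_{it}=1]$ and $\Sigma=\mathbb E[\varepsilon_{it}^2\eta_{it}\eta_{it}'\mid A_{it}=1]$ are at least $1/M$.

Put $r_0=\lceil s\rceil-1$. The $C^s$ norm of a function is the sum of the suprema of its derivatives up to order $r_0$ and the $(s-r_0)$-Hölder constants of those of order $r_0$. Vector values are measured in the Euclidean norm.

**Assumption 3 (Smoothness).** The $C^s$ norms of $g$, $g_X$ and $\pi$ are at most $M$.

**Assumption 4 (Identification of the effects).** The function $m=\pi\cdot(1,g_Z')'$ satisfies

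$$
\mathbb E\|m(\alpha,\gamma_t)-m(\tilde\alpha,\gamma_t)\|^2\ge\|\alpha-\tilde\alpha\|^2/M^2\qquad\text{for all }\alpha,\tilde\alpha\in\Omega_\alpha,
$$

and the same holds with the two arguments interchanged. On a torus, distances are geodesic.

For a fixed $m$, compactness shows that Assumption 4 holds for some $M$ exactly when $\alpha\mapsto m(\alpha,\cdot)$ and $\gamma\mapsto m(\cdot,\gamma)$ are injective with derivatives of full rank. It is enough that $g$ alone has these two properties, which are the ones used by Freeman and Kristensen (2026b). Identification may also come from the regressors or from the network. Effects that enter only $g_X$ or $\pi$ count as part of $(\alpha_i,\gamma_t)$.

We write $\mathcal P$ for the class of distributions satisfying Assumptions 1–4. Our positive results hold along every sequence in $\mathcal P$, and hence uniformly.

### 2.2 Two independent first steps

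Let $I_*$ and $J_*$ be nonrandom sets of rows and columns with $|I_*|/N\to1$ and $|J_*|/T\to1$. The *evaluation sample* $\mathcal E$ consists of the observed entries $e=(i,t)$ in $I_*\times J_*$. Given two estimators $\hat\Gamma_Z^{(1)}$ and $\hat\Gamma_Z^{(2)}$, put $\hat\eta_e^{(j)}=X_e-\hat\Gamma^{(j)}_{X,e}$ and

$$
\hat\beta=\hat\Omega^{-1}\frac1{|\mathcal E|}\sum_{e\in\mathcal E}\hat\eta_e^{(1)}\big(Y_e-\hat\Gamma^{(2)}_{Y,e}\big),\qquad 
\hat\Omega=\frac1{|\mathcal E|}\sum_{e\in\mathcal E}\hat\eta_e^{(1)}\hat\eta_e^{(2)\prime}. \tag{3}
$$

With $\hat\varepsilon_e=Y_e-\hat\Gamma^{(2)}_{Y,e}-\hat\eta_e^{(2)\prime}\hat\beta$, the variance estimator is

$$
\hat V=\hat\Omega^{-1}\hat\Sigma(\hat\Omega^{-1})',\qquad \hat\Sigma=\frac1{|\mathcal E|}\sum_{e\in\mathcal E}\hat\varepsilon_e^2\,\hat\eta_e^{(1)}\hat\eta_e^{(1)\prime}.
$$

**Theorem 1.** *Let Assumptions 1 and 2 hold. Suppose that a $\sigma$-field $\mathcal G$, containing the effects and $\mathcal E$, has the following properties.*

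*(i) Given $\mathcal G$, the arrays $(Z_e)_{e\in\mathcal E}$, $\hat\Gamma_Z^{(1)}$ and $\hat\Gamma_Z^{(2)}$ are independent, and the first has the same law as it has given the effects and $\mathcal E$.*

*(ii) With probability tending to one, every coordinate of either estimator, viewed as a vector indexed by $\mathcal E$, has conditional bias at most $b_n$ in each entry. Its conditional covariance matrix has diagonal entries at most $v_n$ and operator norm at most $\Lambda_n$.*

*If $b_n\to0$, $\Lambda_nv_n\to0$ and $1\le\Lambda_n=o(\sqrt n)$, then*

$$
\hat\beta-\beta=\Omega_X^{-1}\frac1n\sum_{i,t}A_{it}\eta_{it}\varepsilon_{it}+o_P(n^{-1/2})+O_P(b_n^2), \tag{4}
$$

*and $\hat V=\Omega_X^{-1}\Sigma\Omega_X^{-1}+o_P(1)$. If also $b_n=o(n^{-1/4})$, then*

$$
\sqrt{|\mathcal E|}\;\hat V^{-1/2}(\hat\beta-\beta)\to^d\mathcal N(0,I_K). \tag{5}
$$

The leading term of (4) is that of the oracle least squares estimator, which knows $\Gamma_Z$ and uses all observations. The variance $v_n$ may vanish very slowly. The condition on $\Lambda_n$ suits fixed effects, because an error of variance $1/D$ shared by $D$ entries has a covariance matrix of operator norm one. It remains to find a first step whose conditional bias is much smaller than its error.

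## 3 A nearly unbiased estimator of $g_Z$

The estimator depends on a bandwidth $h$ and a fixed polynomial degree $r\ge r_0$. Put

$$
\ell=\lceil\log n\rceil,\qquad N_0=\lfloor N/\ell^2\rfloor,\qquad T_0=\lfloor T/\ell^2\rfloor .
$$

For each of the two first steps, set aside row groups $I_0,\dots,I_\ell$ of size $N_0$ and column groups $J_0,\dots,J_\ell$ of size $T_0$. All groups are disjoint, also across the two first steps. The remaining rows and columns form $I_*$ and $J_*$, so only a fraction $O(1/\ell)$ of the sample is set aside. We now describe one first step.

We call $I_0$ and $J_0$ the *reference* rows and columns. The *working* rows are $\bar I=I_1\cup\dots\cup I_\ell\cup I_*$, and $\bar J$ is defined likewise. For $k=1,\dots,\ell$, the $k$th training sample $\mathcal E_k$ consists of the observed entries in $I_k\times J_k$.

### 3.1 Repeated proxies for the fixed effects

Let $W_{it}=A_{it}(1,Z_{it}')'/p$, whose mean given the effects is $m(\alpha_i,\gamma_t)$. For each coordinate $j\le K+2$, let $R_j\in\mathbb R^{T_0\times\ell}$ hold the leading $\ell$ right singular vectors of $(W_{it,j})_{i\in I_0,t\in J_0}$. Let $w_{tj}\in\mathbb R^\ell$ be row $t$ of $\sqrt{T_0}R_j$, with its entries clipped to $[-\ell,\ell]$.

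Assign each reference column independently and uniformly to one of $r+1$ sets $J_{0,0},\dots,J_{0,r}$. Every working row receives the $r+1$ proxies

$$
\hat\lambda_i^{(q)}=\frac{r+1}{T_0}\sum_{t\in J_{0,q}}\big(W_{it,j}\,w_{tj}\big)_{j\le K+2}\in\mathbb R^{(K+2)\ell},\qquad q=0,\dots,r. \tag{6}
$$

Proxies for the working columns are defined symmetrically, from left singular vectors and a random partition $I_{0,0},\dots,I_{0,r}$ of the reference rows.

### 3.2 Local regression on products of proxies

Choose a maximal subset of $\{\hat\lambda_i^{(0)}:i\in\bar I\}$ whose points are at least $h$ apart. Assign each working row to the point of this subset nearest to $\hat\lambda_i^{(0)}$. This divides the rows into *classes*. In the class with centre $\bar\lambda$, let $U$ hold the leading $d_\alpha$ eigenvectors of $\sum_i(\hat\lambda_i^{(0)}-\bar\lambda)(\hat\lambda_i^{(0)}-\bar\lambda)'$. Define local coordinates

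$$
z_i^{(q)}=U'(\hat\lambda_i^{(q)}-\bar\lambda)/h\in\mathbb R^{d_\alpha}.
$$

For each list $a=(a_1\le\dots\le a_{|a|})$ of coordinates, of length $0\le|a|\le r$, put

$$
Q^\alpha_{i,a}=\prod_{j=1}^{|a|}z^{(0)}_{i,a_j},\qquad \hat P^\alpha_{i,a}=\prod_{j=1}^{|a|}z^{(j)}_{i,a_j}. \tag{7}
$$

The empty list gives the intercept. The vector $Q_i^\alpha$ holds ordinary monomials in one proxy, whereas each entry of $\hat P_i^\alpha$ uses a different proxy for every factor.

Construct column classes and vectors $Q_t^\gamma,\hat P_t^\gamma$ in the same way. A *tile* is the product of a row class and a column class. For $e=(i,t)$, let $Q_e=Q_i^\alpha\otimes Q_t^\gamma$ and $\hat P_e=\hat P_i^\alpha\otimes\hat P_t^\gamma$. Each tile has its own coefficient vector, and $\theta$ stacks these vectors. Let $\mathbf Q_k$ and $\hat{\mathbf P}_k$ be the resulting block-diagonal design matrices on $\mathcal E_k$. The subscript $*$ refers to $\mathcal E$.

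Fix a coordinate of $Z$, and let $\mathbf Z_k$ be its values on $\mathcal E_k$. Starting from $\theta_0=0$, compute

$$
\theta_k=\theta_{k-1}+(\mathbf Q_k'\mathbf Q_k)^{-1}\mathbf Q_k'\big(\mathbf Z_k-\hat{\mathbf P}_k\theta_{k-1}\big),\qquad k=1,\dots,\ell, \tag{8}
$$

using a generalised inverse if necessary. The estimate of that coordinate of $\Gamma_Z$ on $\mathcal E$ is $\hat{\mathbf P}_*\theta_\ell$.

The first round of (8) is an ordinary local polynomial regression on a noisy proxy. Later rounds correct it by fitting residuals formed with the products $\hat P_e$.

## 4 Asymptotic Theory

We require

$$
h\to0,\qquad \omega:=\min\{Dh^2,\ Nh^{d_\alpha},\ Th^{d_\gamma},\ nh^{d_\alpha+d_\gamma}\}\ge\ell^{a_0}, \tag{9}
$$

where $a_0$ is a sufficiently large universal constant. The first term makes the bandwidth larger than the proxy error. The others ensure that classes and tiles are well populated.

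Below, $c$ and $C$ are positive constants that depend only on $K,d_\alpha,d_\gamma,s,M$ and $r$. The letter $L$ denotes $C$ times a universal power of $\ell$. All three may change between occurrences. Only finitely many powers occur, and $a_0$ is chosen so that $L/\sqrt\omega\to0$ for each of them.

Let $\mathcal G$ be generated by the effects, the set $\mathcal E$, and the following items from both first steps:

- the random partitions of the reference rows and columns;
- the data in $I_0\times J_0$, $\bar I\times J_{0,0}$ and $I_{0,0}\times\bar J$;
- the sets $\mathcal E_1,\dots,\mathcal E_\ell$.

The classes, the matrices $U$ and the vectors $Q_e$ are $\mathcal G$-measurable. Lemmas 1–3 impose Assumptions 1–4 and (9). Their conclusions hold on events in $\mathcal G$ whose probability tends to one, and every statement about rows has a counterpart for columns.

### 4.1 The proxies

**Lemma 1.** *There are $\mathcal G$-measurable maps $\Phi,\Phi_0,\dots,\Phi_r$ on $\Omega_\alpha$, with $C^s$ norms at most $C$, such that:*

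*(a) $\|\Phi(\alpha)-\Phi(\tilde\alpha)\|\ge c\|\alpha-\tilde\alpha\|$ for all $\alpha,\tilde\alpha$;*

*(b) $\sup\|\Phi_q-\Phi\|\le L/\sqrt D$ and $\sup\|\nabla\Phi_q-\nabla\Phi\|=o(1)$ for every $q$;*

*(c) $\max_{i\in\bar I}\|\hat\lambda_i^{(0)}-\Phi(\alpha_i)\|\le L/\sqrt D$;*

*(d) given $\mathcal G$, all row and column proxies with $q\ge1$ are independent, and $\hat\lambda_i^{(q)}$ has mean $\Phi_q(\alpha_i)$ and total variance at most $L/(pT)$.*

No gap between singular values is needed. The map $\Phi$ does not have to converge; it only has to separate the effects.

### 4.2 The estimator of $g_Z$

Let $P_i^\alpha$, $P_t^\gamma$, $P_e$ and $\mathbf P_k$ be the conditional means given $\mathcal G$ of the hatted quantities. Put

$$
\mu=pN_0T_0h^{d_\alpha+d_\gamma},\qquad \varrho=L/\sqrt{Dh^2}.
$$

**Lemma 2.** *Uniformly over working rows, tiles and $k\le\ell$:*

*(a) A tile contains at most $C\mu$ entries of $\mathcal E_k$ and at most $L\mu$ entries of $\mathcal E$. A row contains at most $CpT$ entries of either sample.*

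*(b) $\|Q_i^\alpha\|\le C$, $\|Q_i^\alpha-P_i^\alpha\|\le\varrho$, and $\mathbb E[\|\hat P_i^\alpha-P_i^\alpha\|^2\mid\mathcal G]\le L/(pTh^2)$.*

*(c) The eigenvalues of $\mathbf Q_k'\mathbf Q_k$ are at least $c\mu$.*

*(d) For each coordinate $g_{Z,j}$ and tile $\tau$, there is a vector $\theta^*_\tau$ such that $|g_{Z,j}(\alpha_i,\gamma_t)-P_e'\theta_\tau^*|\le Ch^s$ for all $e=(i,t)$ in $\tau$. The coefficients of $\theta_\tau^*$ other than the intercept are bounded by $Ch$.*

Part (d) contains no term in the proxy error, even though the factors in (7) estimate different maps $\Phi_q$.

**Lemma 3.** *The two first steps satisfy conditions (i) and (ii) of Theorem 1 with*

$$
b_n=Ch^s,\qquad v_n=L/\omega,\qquad \Lambda_n=L .
$$

### 4.3 Inference on $\beta$

Theorem 1 and Lemma 3 together give our main positive result.

**Theorem 2.** *Let Assumptions 1–4 and (9) hold. Then*

$$
\hat\beta-\beta=\Omega_X^{-1}\frac1n\sum_{i,t}A_{it}\eta_{it}\varepsilon_{it}+o_P(n^{-1/2})+O_P(h^{2s}).
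$$

*If $\sqrt n\,h^{2s}\to0$, then $\hat\beta$ is asymptotically equivalent to the oracle estimator and (5) holds.*

**Remark 1.** The theorem also gives tests in nonlinear models. Suppose a known residual $\rho(Z_{it},\beta_0)$ is uncorrelated under $\mathbb E_{it}$ with a vector of instruments. The regression of this residual on the instruments is then an instance of (1) with slope zero. Its Wald test is valid whenever that regression satisfies the conditions of Theorem 2. Examples are linear instrumental variables and the gravity model with conditional mean $e^{X_{it}'\beta}g(\alpha_i,\gamma_t)$, for which $\rho=Y_{it}e^{-X_{it}'\beta}$.

### 4.4 Implementation

The estimator uses only spectral decompositions, a greedy clustering and least squares, so it runs in polynomial time. The smoothness need not be known. The bandwidth

$$
h_*=\ell^{a_0}\max\{D^{-1/2},\ N^{-1/d_\alpha},\ T^{-1/d_\gamma},\ n^{-1/(d_\alpha+d_\gamma)}\} \tag{10}
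$$

satisfies (9) whenever it tends to zero. For any degree $r\ge1$, Theorem 2 applies with $\min\{s,r+1\}$ in place of $s$.

In (6), $p$ may be replaced by the share of observed entries in $I_0\times J_0$. This multiplies all proxies by a $\mathcal G$-measurable factor $1+o_P(1)$ and leaves the proofs unchanged.

## 5 Lower bounds

In this section $N\asymp T$, $D\ge\log n$ and $K=1$. Both supports are the $d$-dimensional torus, and $M$ is sufficiently large given $s$ and $d$. Constants may also depend on the bounds on $N/T$.

**Theorem 3.** *There are two sequences in $\mathcal P$ whose slopes differ by at least $2c(D\log n)^{-s}$ and under which the total variation distance between the laws of the observed data tends to zero. Hence every estimator $\tilde\beta$ satisfies*

$$
\liminf_{n\to\infty}\ \sup_{\mathcal P}\ \Pr\big(|\tilde\beta-\beta|\ge c(D\log n)^{-s}\big)\ge\tfrac12 .
$$

*If $D\log n=o(n^{1/(2s)})$, no estimator is uniformly $\sqrt n$-consistent. This last conclusion holds even on the subclass with $\pi=1$ and independent, homoskedastic normal errors.*

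The construction adds to $g$ and $g_X$ a common oscillation whose wavelength is slightly below $D^{-1/2}$. The data cannot reveal its phase in any row or column, so it looks like correlation between the errors of $Y$ and $X$. Weak factors hinder inference in linear factor models (Zhu, 2019; Armstrong et al., 2025). Here a weak factor can be hidden inside a strongly identified effect. The proof combines an oscillating alternative, as in deconvolution (Fan, 1991), with a second moment calculation of the kind used for synchronization by Perry et al. (2016).

The second obstruction does not come from the effects being latent. It is the analogue for our design of the threshold of Robins et al. (2009) with $2d$ observed covariates.

**Theorem 4.** *If $1<s<d/2$, there is an $\epsilon>0$ such that every estimator, even one that observes the effects, satisfies*

$$
\liminf_{n\to\infty}\ \sup_{\mathcal P}\ \Pr\big(|\tilde\beta-\beta|\ge cn^{-1/2+\epsilon}\big)\ge\tfrac12 .
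$$

**Corollary 1.** *Let $D=n^{\kappa+o(1)}$ with $0<\kappa\le1/2$, and let $s^*=\max\{d,1/\kappa\}/2$.*

*(a) If $s>s^*$, the estimator with bandwidth (10) satisfies (5) and has the oracle variance.*

*(b) If $1<s<s^*$, no estimator is uniformly $\sqrt n$-consistent over $\mathcal P$.*

*(c) If $s>\max\{1,d/2\}$, the minimax rate of convergence in probability lies between*

$$
n^{-1/2}+(D\log n)^{-s}\qquad\text{and}\qquad n^{-1/2}+D^{-s}(\log n)^{2sa_0}.
$$

## 6 Conclusion

With strongly identified effects, $N\asymp T$ and $s>\max\{1,d/2\}$, root-$n$ inference requires about $n^{1/(2s)}$ observations per fixed effect, and that many suffice up to logarithms. Higher smoothness thus compensates for sparser data, without a likelihood or a parametric form for the heterogeneity.

We have not determined the exact logarithmic factor, or the boundary when $N$ and $T$ have different orders. Our theory assumes conditionally independent entries, known latent dimensions, and a smooth sorting function bounded away from zero. The sample splitting was chosen to simplify the proofs, and its finite-sample performance has not been studied.

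## A Proofs

### A.1 Proof for Section 2

**Proof of Theorem 1.** For bounded $F$, the average $n^{-1}\sum_{e\in\mathcal E}F(\alpha_i,\gamma_t)$ has mean $\mathbb E[F\mid A_{it}=1]+o(1)$ and variance $O(N^{-1}+T^{-1}+n^{-1})$. In particular, $|\mathcal E|/n\to^P1$. Given $\mathcal G$, the errors are independent across entries and have bounded moments of every order. Chebyshev's inequality and Lyapunov's theorem therefore give

$$
\frac1n\sum_{\mathcal E}\eta_e\eta_e'=\Omega_X+o_P(1),\qquad
\frac1n\sum_{\mathcal E}\varepsilon_e^2\eta_e\eta_e'=\Sigma+o_P(1),\qquad
(n\Sigma)^{-1/2}\sum_{\mathcal E}\eta_e\varepsilon_e\to^d\mathcal N(0,I_K). \tag{A.1}
$$

There are $o_P(n)$ observed entries outside $\mathcal E$, and they contribute $o_P(\sqrt n)$ to $\sum A_{it}\eta_{it}\varepsilon_{it}$.

Put $u_e^{(1)}=\hat\Gamma^{(1)}_{X,e}-\Gamma_{X,e}$ and $u_e^{(2)}=\hat\Gamma^{(2)}_{Y,e}-\hat\Gamma^{(2)\prime}_{X,e}\beta-g(\alpha_i,\gamma_t)$. Then

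$$
|\mathcal E|\,\hat\Omega(\hat\beta-\beta)=\sum_{\mathcal E}(\eta_e-u_e^{(1)})(\varepsilon_e-u_e^{(2)}).
$$

Fix a coordinate of $X$, and write the vectors $u^{(j)}$ as $b^{(j)}+\xi^{(j)}$, where $b^{(j)}$ is the conditional mean. Since $\|\beta\|\le M$, both satisfy the bounds in (ii) up to a constant. By (i), the conditional second moments of the remainder terms are bounded as follows.

- Those of $\varepsilon'u^{(1)}$ and $\eta'u^{(2)}$ are at most $C|\mathcal E|(b_n^2+v_n)$.
- That of $\xi^{(1)\prime}\xi^{(2)}$ is the trace of the product of the two covariance matrices, which is at most $C|\mathcal E|\Lambda_nv_n$.
- Those of $b^{(1)\prime}\xi^{(2)}$ and $b^{(2)\prime}\xi^{(1)}$ are at most $C|\mathcal E|b_n^2\Lambda_n$.

Also $|b^{(1)\prime}b^{(2)}|\le C|\mathcal E|b_n^2$, and $b_n\sqrt{n\Lambda_n}\le nb_n^2+\Lambda_n$. The total remainder is thus $o_P(\sqrt n)+O_P(nb_n^2)$. By the Cauchy–Schwarz inequality and (A.1), $\hat\Omega=\Omega_X+o_P(1)$. This proves (4).

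Finally,

$$
\hat\eta_e^{(1)}\hat\varepsilon_e-\eta_e\varepsilon_e=-u_e^{(1)}\varepsilon_e-\eta_eu_e^{(2)}+u_e^{(1)}u_e^{(2)}-\hat\eta_e^{(1)}\hat\eta_e^{(2)\prime}(\hat\beta-\beta).
$$

By (i), the first three terms have conditional second moments that vanish uniformly in $e$, and $\mathbb E[\|\hat\eta_e^{(1)}\|^2\|\hat\eta_e^{(2)}\|^2\mid\mathcal G]\le C$. The average square of the left side is therefore $o_P(1)$. Hence $\hat\Sigma=\Sigma+o_P(1)$, and the remaining claims follow from (A.1). ∎

### A.2 Proofs for Section 4

Under (9) we have $D\le N,T\le n$. Setting $W_{it}=0$ whenever $\|Z_{it}\|>\ell^2$ changes no entry with probability tending to one, and changes each conditional mean by $o(1/n)$. In tail bounds we may therefore treat $W_{it}$ as bounded by $C\ell^2/p$, with conditional variance at most $C/p$.

We use the matrix Bernstein inequality (Tropp, 2012, Theorem 1.6). Let $E_k$ be independent, mean-zero $N_0\times T_0$ matrices with $\|E_k\|\le B$, and suppose that $\|\sum\mathbb EE_kE_k'\|$ and $\|\sum\mathbb EE_k'E_k\|$ are at most $\sigma^2$. Then

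$$
\Pr\Big(\Big\|\sum E_k\Big\|\ge x\Big)\le(N_0+T_0)\exp\Big(-\frac{x^2}{2\sigma^2+2Bx/3}\Big).
$$

We also use an interpolation bound. If $F$ has $C^s$ norm at most $C$, comparing derivatives with difference quotients gives

$$
\sup\|\nabla F\|\le C\big(u^{-1}\sup\|F\|+u^{\min\{s-1,1\}}\big),\qquad 0<u\le\tfrac12. \tag{A.2}
$$

The constant does not depend on the dimension of the range. Thus $\sup\|F\|=o(1)$ implies $\sup\|\nabla F\|=o(1)$.

**Proof of Lemma 1.** Define

$$
\Phi(\alpha)=\frac1{T_0}\sum_{t\in J_0}\big(m_j(\alpha,\gamma_t)w_{tj}\big)_j,\qquad
\Phi_q(\alpha)=\frac{r+1}{T_0}\sum_{t\in J_{0,q}}\big(m_j(\alpha,\gamma_t)w_{tj}\big)_j .
$$

Clipping changes a number $y$ by at most $y^2/\ell$, and each column of $\sqrt{T_0}R_j$ has mean square one. So for every $x\in\mathbb R^{T_0}$,

$$
\Big\|\frac1{T_0}\sum_tx_tw_{tj}-\frac{R_j'x}{\sqrt{T_0}}\Big\|\le\frac{\max_t|x_t|}{\sqrt\ell}. \tag{A.3}
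$$

In particular, $\|T_0^{-1}\sum_tx_tw_{tj}\|\le2\max_t|x_t|$. Applying this to the derivatives and Hölder quotients of $m_j$ bounds the $C^s$ norms of $\Phi$ and $\Phi_q$ by $C$.

*(a)* Fix $j$. Let $\mathbf W=(W_{it,j})_{I_0\times J_0}/\sqrt{N_0T_0}$, and let $\bar{\mathbf W}$ be its mean given the effects. The matrix Bernstein inequality with $\sigma^2,B\le L/D$ gives $\|\mathbf W-\bar{\mathbf W}\|=o_P(1)$. The Frobenius norm of $\bar{\mathbf W}$ is bounded, so its $(\ell+1)$th singular value is at most $C/\sqrt\ell$. Weyl's inequality then yields

$$
\|\bar{\mathbf W}(I-R_jR_j')\|\le2\|\mathbf W-\bar{\mathbf W}\|+C/\sqrt\ell=o_P(1). \tag{A.4}
$$

Let $F_j(\alpha)=T_0^{-1/2}(I-R_jR_j')(m_j(\alpha,\gamma_t))_{t\in J_0}$, whose $C^s$ norm is bounded. The rows of the matrix in (A.4) are $F_j(\alpha_i)'/\sqrt{N_0}$. Partition $\Omega_\alpha$ into equal boxes of a small fixed diameter $u$. With probability tending to one, each box contains a fraction at least $cu^{d_\alpha}$ of the reference rows. By (A.4), the average of $F_j(\alpha_i)$ over each box is $o_P(1)$. Hence $\sup\|F_j\|\le Cu+o_P(1)$ for arbitrarily small $u$, and (A.2) shows that $F_j$ has Lipschitz constant $o_P(1)$.

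Combining this with (A.3) gives, uniformly in $\alpha\ne\tilde\alpha$,

$$
\frac{\|\Phi(\alpha)-\Phi(\tilde\alpha)\|}{\|\alpha-\tilde\alpha\|}\ge\bigg(\frac1{T_0}\sum_{t\in J_0}\frac{\|m(\alpha,\gamma_t)-m(\tilde\alpha,\gamma_t)\|^2}{\|\alpha-\tilde\alpha\|^2}\bigg)^{1/2}-o_P(1).
$$

As functions of $\gamma_t$, the summands lie in a fixed Hölder ball of exponent $\min\{s-1,1\}$. This ball is totally bounded in the supremum norm, so the law of large numbers holds uniformly over it. Assumption 4 now gives (a).

*(b)* Averaging $\Phi_q$ over the random partition gives $\Phi$. Hoeffding's inequality, with a union bound over coordinates and a $1/n$-net, gives $\|\Phi_q-\Phi\|\le L/\sqrt T\le L/\sqrt D$ on the net. Lipschitz continuity extends this to $\Omega_\alpha$, and (A.2) gives the claim for the derivatives.

*(c), (d)* Condition on the effects, the partitions and the data in $I_0\times J_0$. Different proxies then use disjoint sets of independent entries. The proxy $\hat\lambda_i^{(q)}$ has mean $\Phi_q(\alpha_i)$. Each of its coordinates has variance at most $C/(pT_0)$ and, after truncation, summands bounded by $L/(pT)$. Bernstein's inequality, a union bound and (b) give (c). The remaining information in $\mathcal G$ concerns entries that no proxy with $q\ge1$ uses, which gives (d). ∎

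**Proof of Lemma 2.** *Step 1: counts and classes.* Fix a small $\epsilon>0$, and partition each support into equal boxes with side in $[\epsilon h,2\epsilon h]$. Apply Chernoff's inequality first to the effects and then, conditionally, to the indicators. With probability tending to one, the following counts are all within a factor two of their respective unconditional and conditional means:

- the number of rows or columns of each group, including $I_*$ and $J_*$, in each box;
- the number of entries of each $\mathcal E_k$, and of $\mathcal E$, in each pair of boxes.

The union bound applies because there are polynomially many counts and, by (9), their means are of larger order than $\ell$. In particular, a pair of boxes holds of order $\epsilon^{d_\alpha+d_\gamma}\mu$ entries of $\mathcal E_k$. Chernoff's inequality also bounds each row count by $CpT$.

Consider a class with centre $\bar\lambda$, and let $\bar\alpha$ be the effect of the row that defines the centre. Members have $\|\hat\lambda_i^{(0)}-\bar\lambda\|\le h$, and every working row with $\|\hat\lambda_i^{(0)}-\bar\lambda\|<h/2$ is a member. Since $L/\sqrt D=o(h)$, Lemma 1 gives, for working rows,

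$$
\|\alpha_i-\bar\alpha\|\le ch\ \Longrightarrow\ i\text{ is a member}\ \Longrightarrow\ \|\alpha_i-\bar\alpha\|\le Ch. \tag{A.5}
$$

This proves (a).

*Step 2: nondegeneracy.* In a given tile, put $x_i=(\alpha_i-\bar\alpha)/h$ and $y_t=(\gamma_t-\bar\gamma)/h$, using local charts on a torus. We claim that every polynomial $F(x,y)$ of degree at most $2r$ with a unit coefficient vector satisfies

$$
\sum_{e\in\mathcal E_k\cap\text{tile}}F(x_i,y_t)^2\ge c\mu. \tag{A.6}
$$

By (A.5), the tile contains all entries whose rescaled effects lie in a certain cube of side $c$. This cube can be chosen inside the rescaled support and within a bounded distance of the origin, also at the boundary of the support. By compactness, $\sup|F|\ge c$ on every such cube, and $F$ has Lipschitz constant at most $C$ there. For $\epsilon$ small enough, $|F|\ge c/2$ on a whole pair of boxes inside the cube. Step 1 now gives (A.6).

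The same argument for linear functions of $x$ shows that the class average of $x_ix_i'$ has eigenvalues at least $c$.

*Step 3: local coordinates.* By Lemma 1, the singular values of $\nabla\Phi(\bar\alpha)$ lie in $[c,C]$. Uniformly over classes and members,

$$
(\hat\lambda_i^{(0)}-\bar\lambda)/h=\nabla\Phi(\bar\alpha)x_i+o(1).
$$

The second moment matrix of the left side is therefore within $o(1)$ of a matrix of rank $d_\alpha$. That matrix has the range of $\nabla\Phi(\bar\alpha)$, and its nonzero eigenvalues are at least $c$. The Davis–Kahan theorem gives $\|(I-UU')\nabla\Phi(\bar\alpha)\|=o(1)$. So $G^\alpha=U'\nabla\Phi(\bar\alpha)$ has singular values in $[c,C]$, and $z_i^{(0)}=G^\alpha x_i+o(1)$.

It follows that, for every unit vector $\theta$, we have $Q_e'\theta=F(x_i,y_t)+o(1)$, where $F$ is a polynomial with coefficient norm at least $c$. Together with (A.6) and (a), this proves (c).

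Put $\phi_q(\alpha)=U'(\Phi_q(\alpha)-\bar\lambda)$. By Lemma 1(d),

$$
P^\alpha_{i,a}=h^{-|a|}\prod_{j=1}^{|a|}\phi_{j,a_j}(\alpha_i),\qquad P_e=P_i^\alpha\otimes P_t^\gamma .
$$

We have $\|z_i^{(0)}\|\le1$ and $\|z_i^{(0)}-\phi_q(\alpha_i)/h\|\le L/\sqrt{Dh^2}$. The factors of $\hat P^\alpha_{i,a}$ are conditionally independent, with bounded means and variances at most $L/(pTh^2)=o(1)$. This proves (b).

*Step 4: approximation.* Let $\psi_q$ and $G^\gamma$ be the column counterparts of $\phi_q$ and $G^\alpha$. For lists $a,b$ with $|a|+|b|\le r_0$, define

$$
\varphi_{ab}(\alpha,\gamma)=\prod_{j\le|a|}\phi_{j,a_j}(\alpha)\prod_{j\le|b|}\psi_{j,b_j}(\gamma).
$$

These functions have bounded $C^s$ norms. Let $\mathcal T$ be the matrix whose columns are their Taylor coefficients up to order $r_0$ at $(\bar\alpha,\bar\gamma)$. It is square and has bounded entries.

By Lemma 1(b,c), $\phi_q(\bar\alpha)=o(1)$ and $\nabla\phi_q(\bar\alpha)=G^\alpha+o(1)$. Subtract from each $\phi_q$ an affine function with coefficients $o(1)$, so that these two relations hold without error. Do the same for each $\psi_q$. This changes $\mathcal T$ by $o(1)$.

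After the change, the Taylor expansion of $\varphi_{ab}$ begins with the monomial indexed by $(a,b)$ in $G^\alpha(\alpha-\bar\alpha)$ and $G^\gamma(\gamma-\bar\gamma)$. All other terms have higher degree. The modified matrix is thus block triangular by degree, and its diagonal blocks have bounded inverses. Hence $\|\mathcal T^{-1}\|\le C$.

There are therefore bounded coefficients $c_{ab}$ such that all derivatives of $g_{Z,j}-\sum c_{ab}\varphi_{ab}$ up to order $r_0$ vanish at $(\bar\alpha,\bar\gamma)$. This difference has bounded $C^s$ norm, so by (A.5) it is at most $Ch^s$ on the tile. Taking $\theta^*_{\tau,ab}=h^{|a|+|b|}c_{ab}$, with the remaining coefficients zero, proves (d). ∎

**Proof of Lemma 3.** The two first steps and the evaluation sample use disjoint sets of entries, so condition (i) follows from Assumption 1. All moments below are conditional on $\mathcal G$.

Fix a coordinate of $Z$. Write $\mathbf Z_k=\mathbf g_k+\mathbf u_k$, where $\mathbf g_k$ is the mean, and put

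$$
\Delta_k=\hat{\mathbf P}_k-\mathbf P_k,\qquad \mathbf S_k=(\mathbf Q_k'\mathbf Q_k)^{-1}\mathbf Q_k',\qquad \mathbf H_k=\mathbf S_k(\mathbf Q_k-\mathbf P_k).
$$

Then (8) reads

$$
\theta_k=\mathbf H_k\theta_{k-1}+\mathbf S_k(\mathbf g_k+\mathbf u_k-\Delta_k\theta_{k-1}). \tag{A.7}
$$

The variables $\mathbf u_k$, $\Delta_k$ and $\theta_{k-1}$ are independent, because each round uses new rows and columns. Likewise $\Delta_*$ is independent of $\theta_\ell$. By Lemma 2, the matrices $\mathbf S_k$ and $\mathbf H_k$ are block diagonal across tiles, with $\|\mathbf S_k\|\le C/\sqrt\mu$ and $\|\mathbf H_k\|\le C\varrho$. The intercept columns of $\mathbf H_k$ and $\Delta_k$ are zero.

*Step 1: bias.* Let $\bar\theta_k$ be the mean of $\theta_k$, and let $|\cdot|_\infty$ denote the largest Euclidean norm over tiles. From (A.7),

$$
\bar\theta_k-\theta^*=\mathbf H_k(\bar\theta_{k-1}-\theta^*)+\mathbf S_k(\mathbf g_k-\mathbf P_k\theta^*).
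$$

By Lemma 2(a,d), the last term is at most $Ch^s$ in $|\cdot|_\infty$, and $|\mathbf H_1\theta^*|_\infty\le C\varrho h$. Since $\varrho\to0$, induction gives

$$
|\bar\theta_k-\theta^*|_\infty\le(C\varrho)^kh+Ch^s,\qquad k\ge1 .
$$

In particular, all coefficients of $\bar\theta_k$ other than intercepts are $O(h)$, uniformly in $k\ge0$. For large $n$ we have $(C\varrho)^\ell\le n^{-s}\le h^s$. So the bias of $\hat{\mathbf P}_*\theta_\ell$ is at most $Ch^s$ in every entry.

*Step 2: proxy noise.* Let $\Delta$ be one of $\Delta_1,\dots,\Delta_\ell,\Delta_*$. Let $\theta$ be independent of $\Delta$, with covariance matrix $\mathbf V$ and a mean $\bar\theta$ whose non-intercept coefficients are $O(h)$. We claim that

$$
\|\operatorname{Cov}(\Delta\theta)\|\le L+L\mu\varrho^2\|\mathbf V\|. \tag{A.8}
$$

For a unit vector $x=(x_e)$,

$$
\mathbb E(x'\Delta\theta)^2\le\mathbb E(x'\Delta\bar\theta)^2+\|\mathbf V\|\,\mathbb E\|\Delta'x\|^2 .
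$$

Since $\mathbb E\|\hat P_e-P_e\|^2\le C\varrho^2$, the Cauchy–Schwarz inequality within each tile gives $\mathbb E\|\Delta'x\|^2\le L\mu\varrho^2$.

For the first term, put $\xi_i=\hat P_i^\alpha-P_i^\alpha$ and $\zeta_t=\hat P_t^\gamma-P_t^\gamma$. These vectors are independent with mean zero, and

$$
\hat P_e-P_e=\xi_i\otimes P_t^\gamma+P_i^\alpha\otimes\zeta_t+\xi_i\otimes\zeta_t .
$$

No summand involves the intercept. By independence across rows and Lemma 2(a,b), the contribution of the first summand to $x'\Delta\bar\theta$ has variance at most

$$
\sum_i\frac{L}{pTh^2}\,Ch^2\Big(\sum_t|x_{it}|\Big)^2\le L\sum_{i,t}x_{it}^2=L .
$$

The second summand is symmetric. The terms $\xi_i\otimes\zeta_t$ are uncorrelated across distinct entries, so the third contribution has variance at most $Ch^2\varrho^4$. This proves (A.8).

*Step 3: variance.* Let $\mathbf V_k=\operatorname{Cov}(\theta_k)$. The three random terms in (A.7) are uncorrelated, and $\|\operatorname{Cov}(\mathbf u_k)\|\le C$. By (A.8),

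$$
\|\mathbf V_k\|\le L\varrho^2\|\mathbf V_{k-1}\|+L/\mu\le\tfrac12\|\mathbf V_{k-1}\|+L/\mu,
$$

with $L$ independent of $k$. Thus $\|\mathbf V_\ell\|\le L/\mu$.

The centred estimator is $\mathbf P_*(\theta_\ell-\bar\theta_\ell)+\Delta_*\theta_\ell$, a sum of uncorrelated terms. Lemma 2 gives $\|\mathbf P_*\|^2\le L\mu$, so by (A.8) its covariance matrix has operator norm at most $L$. Each diagonal entry is at most

$$
C\|\mathbf V_\ell\|+C\varrho^2(h^2+\|\mathbf V_\ell\|)\le L/\mu+L/D\le L/\omega. \qquad ∎
$$

### A.3 Proofs for Section 5

Take uniform effects and $\pi=1$. With subscripts denoting coordinates, define

$$
g_X^0=\cos\alpha_1+\cos\gamma_1,\qquad g_Y^0=\sin\alpha_1+\sin\gamma_1+\sum_{j=2}^d\cos(\alpha_j-\gamma_j).
$$

For these functions, the left side of Assumption 4 is at least $\frac12\sum_j|e^{\mathrm i\alpha_j}-e^{\mathrm i\tilde\alpha_j}|^2$, and likewise for $\gamma$. So Assumption 4 holds, and it survives any perturbation whose $C^1$ norm tends to zero. Both proofs use models of the form

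$$
\begin{pmatrix}X_e\\Y_e\end{pmatrix}=\begin{pmatrix}g_X^0\\g_Y^0\end{pmatrix}(\alpha_i,\gamma_t)+\delta\,\zeta_e\begin{pmatrix}1\\1\end{pmatrix}+\mathcal N(0,2I_2), \tag{A.9}
$$

with noise independent across entries.

If $\zeta_e$ is a function of the effects, it belongs to $g_Z$ and the slope is zero. If instead the $\zeta_e$ are i.i.d. with mean zero and variance $\sigma^2$, independent of everything else, then Assumption 2 holds with slope

$$
\beta=\frac{\delta^2\sigma^2}{2+\delta^2\sigma^2}. \tag{A.10}
$$

**Proof of Theorem 3.** Take $\bar D=CD\ge3\log n$ so large that, with probability tending to one, no row or column has more than $\bar D$ observed entries. Let

$$
\nu=\big\lceil7\sqrt{\bar D\log n}\,\big\rceil,\qquad 0<\delta\le\nu^{-s}.
$$

Under $\mathbb P_1$, let $\zeta_e=\cos(\vartheta_i-\varphi_t)$, with phases $\vartheta_i=\nu\alpha_{i1}$ and $\varphi_t=\nu\gamma_{t1}$ modulo $2\pi$. The perturbation has bounded $C^s$ norm and vanishing $C^1$ norm. Under $\mathbb P_0$, let the $\zeta_e$ be cosines of i.i.d. uniform angles. Both models lie in $\mathcal P$, and by (A.10) their slopes differ by at least $c\delta^2$. We show that their total variation distance vanishes.

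*Step 1: a more informative experiment.* Put $a_i=(\cos\alpha_{i1},\sin\alpha_{i1})'$ and $b_t=(\cos\gamma_{t1},\sin\gamma_{t1})'$. Split the noise in (A.9) into two independent halves, and define

$$
S_e=a_i+b_t+\mathcal N(0,I_2),\qquad O_e=\delta\zeta_e(1,1)'+\mathcal N(0,I_2).
$$

The data equal $S_e+O_e$ plus a function of the other coordinates of the effects. Those coordinates are independent of $(A,S,O)$, so it suffices to compare the laws of $(A,S,O)$.

Let $\tau^2=1/(2\bar D)$. Define $\tilde a_i=a_i+\tau\xi_i$ and $\tilde b_t=b_t+\tau\tilde\xi_t$, with independent standard normal vectors $\xi_i,\tilde\xi_t\in\mathbb R^2$. Let $B$ be the incidence matrix of the observed graph, whose row $(i,t)$ has ones at $i$ and at $t$. When all degrees are at most $\bar D$, we have $\|B\|^2\le2\bar D$. Then $S$ can be generated as

$$
S_e=\tilde a_i+\tilde b_t+\upsilon_e,\qquad \upsilon\mid A\sim\mathcal N\big(0,(I-\tau^2BB')\otimes I_2\big),
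$$

with $\upsilon$ independent of everything else given $A$. This mechanism is the same under both models. It therefore suffices to compare the laws of $(A,\tilde a,\tilde b,O)$.

*Step 2: the phases remain hidden.* Except with probability $e^{-\bar D}\le n^{-3}$, we have $\|\tilde a_i\|\le2$. Given such an $\tilde a_i$, the density of $\alpha_{i1}$ is proportional to $\exp\{u\cos(x-x_0)\}$ for some $x_0$, where $u=\|\tilde a_i\|/\tau^2\le4\bar D$.

Shift the contour of integration by $\mathrm iy$, and use $\operatorname{Re}\cos(x+\mathrm iy)\le\cos x+y^2$ for $0\le y\le1$. With $y=\nu/(8\bar D)\le1$, this gives, for every integer $j\ge1$,

$$
\big|\mathbb E[e^{\mathrm ij\vartheta_i}\mid\tilde a_i]\big|\le\exp(4\bar Dy^2-j\nu y)\le\exp\Big(-\frac{j\nu^2}{16\bar D}\Big)\le n^{-3j}.
$$

The conditional law of $\vartheta_i$ is thus within $O(n^{-3})$ of uniform in total variation. The same holds for $\varphi_t$, and $N+T\le2n$. At a total variation cost of $o(1)$, we may take all phases to be i.i.d. uniform and independent of $(\tilde a,\tilde b)$. Then $(\tilde a,\tilde b)$ is independent of $(A,O)$ under both models, and only the laws of $(A,O)$ remain to be compared.

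*Step 3: the second moment.* Let $f_x$ be the density of $\mathcal N(\delta\cos x\,(1,1)',I_2)$, and let $\bar f$ be its average over uniform $x$. Put

$$
\Psi(x,y)=\int\frac{(f_x-\bar f)(f_y-\bar f)}{\bar f}\ \ge-1 .
$$

With primes denoting an independent copy of the phases, the second moment of the likelihood ratio under $\mathbb P_0$ is

$$
\mathbb E\prod_{i,t}\big\{1+p\Psi(\vartheta_i-\varphi_t,\vartheta_i'-\varphi_t')\big\}\le\mathbb E\exp\Big\{p\sum_{i,t}\Psi(\vartheta_i-\varphi_t,\vartheta_i'-\varphi_t')\Big\}. \tag{A.11}
$$

By Jensen's inequality, $\bar f$ is at least $e^{-\delta^2}$ times the standard normal density. So $\partial_xf_x$ has norm at most $C\delta$ in $L^2(1/\bar f)$. Expand $f_x=\sum_j\hat f_je^{\mathrm ijx}$ in this space, noting that $\hat f_0=\bar f$. The Cauchy–Schwarz inequality and Parseval's identity give $\sum_{j\ne0}\|\hat f_j\|\le C\delta$. Therefore

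$$
\Psi(x,y)=\sum_{j,l\ne0}c_{jl}e^{\mathrm i(jx+ly)},\qquad c_\Sigma:=\sum_{j,l\ne0}|c_{jl}|\le C\delta^2 .
$$

Let $U_{jl}=\sum_ie^{\mathrm i(j\vartheta_i+l\vartheta_i')}$ and $V_{jl}=\sum_te^{\mathrm i(j\varphi_t+l\varphi_t')}$. The exponent in (A.11) is at most

$$
\sum_{j,l\ne0}\frac{|c_{jl}|}{c_\Sigma}\;\epsilon_n\Big(\frac{|U_{jl}|^2}N+\frac{|V_{jl}|^2}T\Big),\qquad \epsilon_n=\tfrac12p\sqrt{NT}\,c_\Sigma\le CD\delta^2\to0 .
$$

Each $U_{jl}$ is a sum of $N$ independent uniform unit vectors in the plane. Such a vector $w$ satisfies $\mathbb Ee^{v'w}\le e^{\|v\|^2/4}$. With $G\sim\mathcal N(0,I_2)$, it follows that

$$
\mathbb Ee^{\epsilon_n|U_{jl}|^2/N}=\mathbb Ee^{\sqrt{2\epsilon_n/N}\,G'U_{jl}}\le\mathbb Ee^{\epsilon_n\|G\|^2/2}=(1-\epsilon_n)^{-1}.
$$

The same bound holds for $V_{jl}$, which is independent of $U_{jl}$. By convexity of the exponential, (A.11) is at most $(1-\epsilon_n)^{-2}\to1$. The total variation distance therefore tends to zero. Taking $\delta=\nu^{-s}$ proves the first claim, and Le Cam's two-point argument gives the bound for estimators.

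*Step 4: normal errors.* Suppose that $D\log n=o(n^{1/(2s)})$. Take $\delta^2=\min\{\nu^{-2s},n^{-1/3}\}$, so that $\sqrt n\delta^2\to\infty$. Under $\mathbb P_0$, replace the $\zeta_e$ by $\mathcal N(0,1/2)$ variables. This preserves the slope (A.10) and makes $\eta_e$ and $\varepsilon_e$ independent and normal.

The replacement also preserves the first three moments of $\sqrt2\delta\zeta_e$. Let $\Delta_j$ be the change in its $j$th moment, so that $\Delta_j^2\le(C\delta^2)^jj!$. The Hermite expansion of a normal mixture and the lower bound on $\bar f$ show that the $\chi^2$ divergence per observed entry is at most

$$
C\sum_{j\ge4}\Delta_j^2/j!\le C\delta^8 .
$$

The total Kullback–Leibler divergence is at most $Cn\delta^8\to0$. Since $\mathbb P_1$ already has normal errors, the last claim follows. ∎

**Proof of Theorem 4.** Put $\nu=\lceil n^{(1/2+4\epsilon)/d}\rceil$ and $\delta^2=n^{-1/2+\epsilon}$. Since $s<d/2$, we can choose $\epsilon>0$ so small that $\delta\nu^s\sqrt{\log n}\to0$.

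Normalising translates of a smooth bump gives $\nu^{2d}$ functions $\psi_j$ on $\Omega_\alpha\times\Omega_\gamma$ with $\sum_j\psi_j^2=1$. Their $C^s$ norms are at most $C\nu^s$, and their supports have diameter at most $C/\nu$ and bounded overlap.

Under the alternative, let $\zeta_e=\sum_j\xi_j\psi_j(\alpha_i,\gamma_t)$, with a prior that makes the $\xi_j$ i.i.d. standard normal. With prior probability tending to one, the perturbation has vanishing $C^s$ norm. It then gives a member of $\mathcal P$ with slope zero. Under the null, let the $\zeta_e$ be i.i.d. standard normal, so that the slope is at least $c\delta^2$.

Given the effects and $A$, the null law and the prior mixture are both normal. Their means agree, and their covariance matrices are at least $2I$. The covariances differ only at pairs of distinct observed entries whose effects lie within $C/\nu$, and there by at most $\delta^2$. Since $D\le\sqrt n$, the expected number of such pairs is at most

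$$
C(n^2\nu^{-2d}+nD\nu^{-d})\le Cn^{1-4\epsilon}.
$$

The squared Frobenius distance between the covariance matrices is thus $O_P(n^{-2\epsilon})$. So the conditional Kullback–Leibler divergence tends to zero in probability, and the total variation distance tends to zero. Le Cam's argument completes the proof. ∎

**Proof of Corollary 1.** Since $N\asymp T$, both are at least $c\sqrt n$. Hence

$$
h_*^{2s}\le C\ell^{2sa_0}\big(D^{-s}+n^{-s/d}\big).
$$

Theorem 2 gives (a) and the upper bound in (c). Part (b) follows from Theorem 3 if $s<1/(2\kappa)$, and from Theorem 4 if $s<d/2$.

Theorem 3 also gives the term $(D\log n)^{-s}$ of the lower bound in (c). For the term $n^{-1/2}$, hold $(g_X^0,g_Y^0)$ fixed, take independent standard normal errors, and compare the slopes $0$ and $c/\sqrt n$. Their Kullback–Leibler divergence is $c^2/2$, so Le Cam's argument applies. ∎
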